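\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ques}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Failure of bi-Lipschitz factorization]{Failure of factorization in the bi-Lipschitz homeomorphism group in dimension at least four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the group of bi-Lipschitz homeomorphisms of $\R^n$, or of a Riemannian $n$-manifold. The factorization problem asks whether each of its elements is a finite composition of $(1+\varepsilon)$-bi-Lipschitz maps. We prove that the answer is negative for all $n\geq4$, and that it stays negative when $1+\varepsilon$ is replaced by an arbitrarily large constant. In particular, the group is not generated by any set of maps of uniformly bounded distortion. Our examples on $\R^n$ have compact support and preserve volume. The cases $n=2,3$ are left open.
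\end{abstract}

\keywords{bi-Lipschitz homeomorphism group, factorization, scaling threshold, equivariant blow-up, barbell diffeomorphism}
\maketitle
\tableofcontents

\section{Introduction}

Let $M$ be a connected smooth Riemannian manifold. A homeomorphism $h$ of $M$ is \emph{$L$-bi-Lipschitz} if
\[
L^{-1}d(z,z')\leq d(h(z),h(z'))\leq L\,d(z,z')\qquad\text{for all }z,z'\in M.
\]
The homeomorphisms that have this property for some $L$ form a group $\Lip(M)$.

\begin{defn}
For $L\geq1$, we denote by $\Lip_L(M)\subset\Lip(M)$ the subgroup consisting of the finite compositions of $L$-bi-Lipschitz homeomorphisms.
\end{defn}

\begin{ques}[Factorization problem]\label{q:main}
Let $M=\R^n$ or $S^n$. Is $\Lip_{1+\varepsilon}(M)=\Lip(M)$ for every $\varepsilon>0$?
\end{ques}

For $n=1$ the answer is yes, as one sees by interpolating $\log|h'|$. The question is the metric counterpart of the factorization problem for quasiconformal maps \cite{Ge}, which in the plane is solved by the measurable Riemann mapping theorem.

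\subsection{Statement of main results}

The closest earlier results on Question \ref{q:main} are these.
\begin{itemize}
\item (Freedman--He \cite{FH}) The logarithmic spiral maps of the plane factor, but the number of factors needed grows like a power of the distortion rather than like its logarithm. See also \cite{GM,AIPS}.
\item (Fletcher--Markovic \cite{FM}) Every $C^1$ diffeomorphism of $S^n$ lies in $\Lip_{1+\varepsilon}(S^n)$ for all $\varepsilon>0$.
\item (David--Romney--Schul \cite{DRS}) Every bi-Lipschitz embedding of $[0,1]^n$ in $\R^n$ agrees with an element of $\Lip_{1+\varepsilon}(\R^n)$ outside a set of arbitrarily small measure.
\end{itemize}
The latest account of the problem known to us is \cite{DRS}, where it is recorded as open. We answer it in the negative for all $n\geq4$, in a strong form.

\begin{thm}\label{thm:main}
Let $n\geq4$ and $L\geq1$. There is a compactly supported, volume preserving, bi-Lipschitz homeomorphism of $\R^n$ which is not a finite composition of $L$-bi-Lipschitz homeomorphisms of $\R^n$.
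\end{thm}

The factors are not required to preserve volume or to have compact support. The case $L=2$ already gives a single map which answers Question \ref{q:main} for all $\varepsilon\leq1$. By Gronwall's inequality, this map is not the time-one map of any time-dependent vector field whose Lipschitz constant is integrable in time.

The obstruction is local, and it survives when arbitrary diffeomorphisms are admitted as factors.

\begin{thm}\label{thm:manifold}
Let $\dim M\geq4$ and $L\geq1$. Every nonempty open subset of $M$ contains the compact support of a bi-Lipschitz homeomorphism which is not a finite composition of $L$-bi-Lipschitz homeomorphisms and $C^1$ diffeomorphisms of $M$.
\end{thm}

Since $\Lip(M)=\bigcup_L\Lip_L(M)$, we obtain the following. The last assertion is the coset construction of \cite[I.6.1]{Se}.

\begin{cor}
If $\dim M\geq4$, then $\Lip(M)$ is the union of an increasing sequence of proper subgroups. It therefore acts on a tree without a global fixed point.
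\end{cor}

There is also a consequence which concerns smooth maps only: the number of factors cannot be bounded in terms of the distortion.

\begin{cor}\label{cor:smooth}
Let $n\geq4$ and $L>1$. There are $K<\infty$ and smooth volume preserving $K$-bi-Lipschitz diffeomorphisms $f^{(m)}\in\Lip_L(\R^n)$ for which the least number of $L$-bi-Lipschitz factors tends to infinity with $m$. For $n=4$ they are supported in the unit cube.
\end{cor}

\subsection{Mather--Rybicki's constructions at a scaling threshold}

Our construction has a parallel in Oh's work \cite{Oh} on contactomorphism groups of finite regularity, which refines constructions of Mather \cite{Ma2} and Rybicki \cite{Ry}. There a map is cut into pieces, which are shifted and conjugated by a dilation with a large parameter $A$. The pieces are then rolled up onto a cylinder and compared with maps that are equivariant under translations. The outcome is governed by one power of $A$, which weighs the effect of the dilation against the number of translates. At the regularity where the exponent vanishes, the scheme gives no contraction.

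We use similar operations in a situation where the exponent vanishes, and we use them to accumulate an obstruction. No theorem of \cite{Oh} is needed. The proof has three ingredients.
\begin{enumerate}
\item \emph{Scaling and shifting.} We unfold a diffeomorphism of the cylinder $S^1\times\R^3$ to a periodic diffeomorphism $g$ of $\R\times\R^3$. We place disjoint copies of $g$ at all scales $A^{-m}$ around a self-similar family $\R\times C$ of parallel lines. The $r$-th derivative of a copy has size $A^{m(r-1)}$, and a unit segment of each line passes $A^m$ periods of length $A^{-m}$. At $r=1$ both counts are independent of $m$. So the product $f$ of all copies is bi-Lipschitz, and each line sees the same picture at every scale.
\item \emph{Equivariance.} A Lipschitz map is differentiable almost everywhere along each line. Hence, in a suitable blow-up of any factorization of $f$, all partial products are equivariant under translations on $\R\times C$.
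\item \emph{An invariant of equivariant maps.} The map $g$ is supported in $\R\times T$, where $T$ is a knotted solid torus. It is obtained by sending a finger of a line once around $T$ and spinning the finger about the line itself. A winding number detects this. If an $L$-bi-Lipschitz step between two equivariant maps contributed to the winding, then a polygon with about $2L^4$ edges would run once around a deformed copy of $T$. A sufficiently complicated knot rules this out.
\end{enumerate}

Several ideas are borrowed from elsewhere. The map $g$ is a barbell diffeomorphism in the sense of Budney and Gabai \cite{BG}, and the loop of arcs behind it is of the kind detected by Dax's invariant \cite{Da,Ga}. Ingredient (2) is an elementary case of the differentiability of Lipschitz maps with respect to singular measures \cite{AM}. Burago--Kleiner \cite{BK} and McMullen \cite{Mc} played a pattern repeated at all scales against a Lipschitz bound in their work on Jacobians. Lemma \ref{lem:polygon} adapts the classical computation of the Alexander module of a satellite knot.

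\subsection{Discussion and open problems}

No homomorphism can separate our map $f$ from the maps of small distortion, because of the infinite repetition trick of \cite{Ma1}. Let $\phi$ be the time-one map of a compactly supported smooth flow. Suppose that $\phi$ is a contracting homothety on a ball containing the support of $f$, and that the forward images of the support are disjoint. Then $F=\prod_{i\geq0}\phi^if\phi^{-i}$ is bi-Lipschitz and $f=F\phi F^{-1}\phi^{-1}$. Thus $f$ lies in the normal closure of $\Lip_{1+\varepsilon}(\R^n)$. Our invariant is defined only after a blow-up.

We need three dimensions for the knot and at least one more for differentiation. Differentiation along a null family of lines is also unavailable for quasiconformal maps. So the method does not decide the following.

\begin{ques}
What is the answer to Question \ref{q:main} for $n=2$ and $n=3$? Is there an analogue of Theorem \ref{thm:main} for quasiconformal maps?
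\end{ques}

Section \ref{sec:notation} fixes the notation. Part 1 constructs $g$ and $f$. Part 2 defines the winding and estimates it. Part 3 performs the blow-up and completes the proofs.

\section{Notations and conventions}\label{sec:notation}

We fix $n\geq4$ and $L\geq1$, and put
\[
k=n-3,\qquad \nu=\lfloor2L^4\rfloor+2.
\]
We write $\R^n=V\times\R^3$ with $V=\R^k$, and denote its points by $(x,y)$. The first basis vector of $V$ is $e$.

\subsection{Facts from knot theory}

For a tame knot in $\R^3$, its \emph{Alexander rank} is the dimension of the first rational homology of the infinite cyclic cover of its complement. It equals the degree of the Alexander polynomial. We use the following standard facts \cite{Li}.
\begin{itemize}
\item[(K1)] The Alexander rank is at most the first Betti number of any Seifert surface. By Seifert's algorithm, it is therefore at most the number of crossings of any diagram.
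\item[(K2)] The $(2,2j+1)$ torus knot has Alexander rank $2j$.
\item[(K3)] The infinite cyclic cover $\wt Y$ of a knot exterior $Y$ has a cylinder as its boundary, and $H_1(\partial\wt Y)\to H_1(\wt Y)$ is zero. Indeed, the core of this cylinder bounds a lifted Seifert surface.
\end{itemize}

\subsection{The reference configuration}

\begin{enumerate}
\item $\overline T\subset(0,1)^3$ is a solid torus whose core is the $(2,2\nu^2+1)$ torus knot, and $T$ is its interior. By thickening a lattice polygon, we take $\overline T$ to be a union of closed cubes of a rational grid. We fix a rational point $y_*\in T$.
\item We put
\[
N=V\times\overline T,\qquad P=V\times\{y_*\},\qquad Z=\partial N\cup P.
\]
\item $\wt N\cong V\times\R\times D^2$ is the universal cover of $N$, with the lifted length metric. Its boundary is connected. We fix a generator $\tau$ of the deck group and a lift $P_0$ of $P$, and put $P_i=\tau^iP_0$.
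\item $X=\wt N\setminus P_1$. This space is homotopy equivalent to $S^2$, and we identify $H_2(X)$ with $\Z$.
\item $a\in P_0$ is the point above $(0,y_*)$, and $b\in\partial\wt N$ is a point above $\{0\}\times\partial T$.
\item $\Omega$ is the space of continuous paths in $X$ from $a$ to $b$, with the uniform topology. It is path connected, since $X$ is simply connected.
\end{enumerate}

A loop in $\Omega$ sweeps out a $2$-sphere in $X$. We fix a continuous map
\[
\theta:\Omega\to\R/\Z
\]
whose degree on each loop is the class of this sphere in $H_2(X)$. To obtain it, take a map $X\to\mathbb{CP}^\infty$ inducing an isomorphism on $\pi_2$, and recall that the space of paths between two points of $\mathbb{CP}^\infty$ is homotopy equivalent to a circle.

\part{Construction of the homeomorphism}

\section{The model diffeomorphism and its unfolding}\label{sec:model}

In the next proposition we take $n=4$, so that $P$ is a line. We put $W=(0,1)\times T$. Diffeomorphisms supported in $W$ are lifted to $\wt N$ so as to fix $\partial\wt N$.

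\begin{prop}\label{prop:model}
There is a smooth volume preserving diffeomorphism $g$ of $\R^4$, with compact support in $W\setminus P$, which has the following properties.
\begin{enumerate}
\item It is smoothly isotopic to the identity with compact support in $W$.
\item Let $\gamma\in\Omega$ lie in the slice $x=0$, and regard $\Sigma=[0,1]\times\gamma$ as a singular $2$-chain. Then the cycle $\wt g\Sigma-\Sigma$ generates $H_2(X)$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: spinning one segment about another.}
Choose a box $\mathcal B=J\times\Delta\subset W$, where $J$ is a closed interval and $\Delta$ is a closed round ball with center $y_1$. Let $y_2\neq y_1$ be an interior point of $\Delta$. We call $J\times\{y_1\}$ and $J\times\{y_2\}$ the first and the second segment of the box.

Let $c$ be a smooth map from $J\times[0,1]$ to the sphere with center $y_1$ through $y_2$. We require that $c$ equal $y_2$ near the boundary of the square and have degree one. Let $\chi$ be a bump function on $\R^3$ with very small support, equal to $1$ near $0$. Denote by $\beta_s$ the flow of the time-dependent vector field
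\[
(x,y)\longmapsto\bigl(0,\ \chi(y-c(x,s))\,\partial_sc(x,s)\bigr).
\]
Then $\beta_s$ is supported in $\Int\mathcal B$ and is the identity near the first segment. Near the second segment we have $\beta_s(x,y)=(x,y-y_2+c(x,s))$. Hence $\beta=\beta_1$ is the identity near both segments.

\emph{Step 2: passing the line twice through the box.}
Choose a smoothly embedded line $P'$ which agrees with $P$ outside a compact subset of $W$ and meets $\mathcal B$ exactly in the two segments. We require that it run along the first segment, then go once around $T$ in the direction of $\tau$, and then run along the second segment. We choose its remaining part so that $P'$ is homotopic to $P$ relative to the ends.

Homotopic arcs in a $4$-manifold are isotopic, by general position. Isotopy extension gives a diffeomorphism $\kappa$, compactly supported in $W$, with $\kappa(P)=P'$. Put $g=\kappa^{-1}\beta\kappa$. This map has compact support in $W\setminus P$ and satisfies (1).

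\emph{Step 3: the homology class.}
Put $P_i'=\wt\kappa(P_i)$ and $\Sigma'=\wt\kappa\Sigma$. We must show that $\wt\beta\Sigma'-\Sigma'$ generates $H_2(\wt N\setminus P_1')$. Number the lifts $\mathcal B_i$ of the box so that $P_i'$ contains the first segment of $\mathcal B_i$ and the second segment of $\mathcal B_{i+1}$. The boundary of $\Sigma'$ meets these boxes only along $P_0'$, and it traverses each of the two segments in $P_0'$ once.

We deform $\wt\beta$ to the identity in each box separately. For $i\neq1$, the box $\mathcal B_i$ contains at most one segment of $P_0'\cup P_1'$. There we use Alexander's trick, centered at a point of that segment if there is one. This isotopy is supported in the box and fixes $P_0'\cup P_1'$.

The box $\mathcal B_1$ has its first segment in $P_1'$ and its second segment in $P_0'$. There we use $\beta_s$, which fixes $P_1'$. The whole isotopy thus preserves $\wt N\setminus P_1'$, and it moves $\partial\Sigma'$ only along the second segment of $\mathcal B_1$. Consequently $\wt\beta\Sigma'-\Sigma'$ is homologous, up to sign, to the track
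\[
(x,s)\longmapsto(x,c(x,s))\in\mathcal B_1\setminus P_1'.
\]
Since $c$ has degree one, the track is homologous to a linking sphere of $P_1'$. This proves (2).

\emph{Step 4: volume.}
The manifold $W\setminus P$ is connected, and $g^*\mathrm{vol}-\mathrm{vol}$ has compact support in it and integral zero. By Moser's argument \cite{Mo}, there is a diffeomorphism $\psi$, isotopic to the identity with compact support in $W\setminus P$, such that $g\psi$ preserves volume. Replacing $g$ by $g\psi$ affects neither (1) nor (2).
\end{proof}

The map $g$ is the identity near $x=0$ and $x=1$, so it defines a diffeomorphism of the cylinder $(\R/\Z)\times\R^3$. From now on $g$ denotes its unfolding, that is, the extension of $g|_{[0,1]\times\R^3}$ which commutes with the unit translation in $x$. For $n>4$ we let $g$ act on the variables $(x_1,y)$ and leave $x'=(x_2,\dots,x_k)$ unchanged. We put
\[
K=\max\{\|Dg\|_\infty,\|Dg^{-1}\|_\infty\}.
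\]

\section{Scaling and shifting of the supports}\label{sec:scaling}

Divide $[0,1]^3$ into closed cubes of side $1/A$. We choose the integer $A$ so that $\overline T$ is a union of such cubes and $y_*$ is a vertex of one of them, say $Q_*$. We take $A$ so large that $Q_*\subset T$ and $g$ is the identity near $V\times Q_*$. Then $g$ is supported in $V\times H$, where $H$ is the open set
\[
H=T\setminus Q_*.
\]

Let $\mathcal Q$ be the set of cubes disjoint from $H$. It consists of $Q_*$ and of all cubes not contained in $\overline T$. For $Q\in\mathcal Q$, let $S_Q$ be the homothety of ratio $1/A$ taking $[0,1]^3$ onto $Q$. For a word $w=Q_1\cdots Q_m$, of length $|w|=m\geq0$, put $S_w=S_{Q_1}\circ\cdots\circ S_{Q_m}$. Define
\[
C=\bigcap_m\ \bigcup_{|w|=m}S_w([0,1]^3).
\]

\begin{lem}\label{lem:C}
\begin{enumerate}
\item The set $S_{w'}(H)$ meets $S_w([0,1]^3)$ only if $w'$ begins with $w$. In particular, the sets $S_w(H)$ are disjoint from each other and from $C$.
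\item $Z\subset V\times C$.
\end{enumerate}
\end{lem}

\begin{proof}
If $w'$ is a proper initial part of $w$, the two sets in (1) are disjoint by the definition of $\mathcal Q$. If neither word begins with the other, their cubes have disjoint interiors, and $S_{w'}(H)$ lies in the interior of its cube. This proves (1).

Every cube touching $\partial[0,1]^3$ belongs to $\mathcal Q$. By induction on $m$ it follows that $\partial[0,1]^3\subset C$, and hence that $\partial Q\subset C$ for every $Q\in\mathcal Q$. These boundaries cover $\partial T\cup\{y_*\}$.
\end{proof}

For $|w|=m$ and $v\in A^{-m}\Z^k$, consider the shifted scaling
\[
\rho_{w,v}(x,y)=(v+A^{-m}x,\ S_w(y)),
\]
and put $g_w=\rho_{w,v}\,g\,\rho_{w,v}^{-1}$. By the periodicity of $g$, this does not depend on $v$. The map $g_w$ is supported in $V\times S_w(H)$, and
\begin{equation}\label{eq:scaling}
\|D^r(g_w^{\pm1}-\id)\|_\infty=A^{m(r-1)}\|D^r(g^{\pm1}-\id)\|_\infty,\qquad r\geq0.
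\end{equation}

\begin{prop}\label{prop:fper}
The products $\prod_{|w|\leq m}g_w$ are smooth, volume preserving and $K$-bi-Lipschitz. They converge uniformly to a volume preserving $K$-bi-Lipschitz homeomorphism $f_{\mathrm{per}}$ such that
\begin{enumerate}
\item $f_{\mathrm{per}}=\id$ on $V\times C$;
\item $f_{\mathrm{per}}=g$ on $V\times(\overline T\setminus\Int Q_*)$;
\item $\rho_{w,v}^{-1}\,f_{\mathrm{per}}\,\rho_{w,v}=f_{\mathrm{per}}$ on $V\times[0,1]^3$, for all $w$ and $v$ as above.
\end{enumerate}
\end{prop}

\begin{proof}
The supports of the $g_w$ are disjoint, and conjugation by a homothety does not change the values of the differential. So the finite products and their inverses have Jacobian one and differentials of norm at most $K$. Both sequences converge uniformly, by \eqref{eq:scaling} with $r=0$. Properties (1)--(3) follow from Lemma \ref{lem:C}(1).
\end{proof}

It remains to cut off the support. Each $g_w$ is the identity near the hyperplanes $x_1=0$ and $x_1=1$. Let $f^{(m)}$ be the diffeomorphism equal to $\prod_{|w|\leq m}g_w$ between these hyperplanes and to the identity elsewhere. The uniform limit $f^{(\infty)}$ acts on $\zeta=(x_1,y)\in\R^4$ by $\zeta\mapsto\zeta+u(\zeta)$, where $u$ is Lipschitz and supported in $[0,1]^4$.

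If $n=4$, we put $f=f^{(\infty)}$. If $n>4$, we choose a compactly supported Lipschitz function $\lambda:\R^{n-4}\to[0,1]$ equal to $1$ on $[0,1]^{n-4}$, and put
\[
f(\zeta,x')=\bigl(\zeta+\lambda(x')\,u(\zeta/\lambda(x')),\ x'\bigr),
\]
with $f(\zeta,x')=(\zeta,x')$ where $\lambda(x')=0$. The function $(\zeta,\lambda)\mapsto\lambda u(\zeta/\lambda)$ is Lipschitz, because $u$ is Lipschitz with compact support. The inverse of $f$ has the same form, and $f$ preserves volume on each slice $x'=\mathrm{const}$. In all cases, therefore, $f$ is a compactly supported, volume preserving, bi-Lipschitz homeomorphism, and
\begin{equation}\label{eq:local}
f=f^{(\infty)}=f_{\mathrm{per}}\qquad\text{on }[0,1]^k\times\R^3.
\end{equation}

\part{Estimates on the winding of equivariant maps}

\section{Winding of families: definition and products}

\begin{defn}
A \emph{family} is a path $(\xi_t)_{t\in\R}$ of homeomorphisms of $\R^n$, continuous for locally uniform convergence, such that $\xi_0=\id$, each $\xi_t$ fixes $Z$ pointwise, and the $\xi_t$ have a common bi-Lipschitz constant.
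\end{defn}

By continuity in $t$, a family preserves $N$. It lifts to a path $\wt\xi_t$ of homeomorphisms of $\wt N$ with $\wt\xi_0=\id$. The lifts fix the preimage of $Z$ pointwise and are uniformly bi-Lipschitz. By the Arzel\`a--Ascoli theorem, their closure $\mathcal K_\xi$ is a compact set of homeomorphisms with the same two properties. In particular, each element of $\mathcal K_\xi$ preserves $X$ and acts on $\Omega$.

\begin{defn}[Winding]
For $\gamma\in\Omega$, let $t\mapsto\Theta_\xi(t,\gamma)\in\R$ be the continuous lift of
\[
t\longmapsto\theta(\wt\xi_t\gamma)-\theta(\gamma)\in\R/\Z
\]
which vanishes at $t=0$. We call $\xi$ \emph{tame} if $\Theta_\xi(\cdot,\gamma)$ is bounded for some $\gamma\in\Omega$.
\end{defn}

\begin{lem}\label{lem:tame}
\begin{enumerate}
\item If $\xi$ is tame, then $\Theta_\xi$ is bounded on $\R\times\mathcal C$ for every compact set $\mathcal C\subset\Omega$.
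\item If $\xi$ and $\zeta$ are tame, then so is $(\zeta_t\xi_t)_{t\in\R}$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\gamma\in\Omega$. Since $\mathcal K_\xi$ is compact, $\gamma$ has a neighborhood $\mathcal O$ such that $\theta(\eta\gamma')$ and $\theta(\eta\gamma)$ are at distance less than $1/4$ for all $\eta\in\mathcal K_\xi$ and $\gamma'\in\mathcal O$. By continuity in $t$,
\[
|\Theta_\xi(t,\gamma')-\Theta_\xi(t,\gamma)|\leq\tfrac12\qquad(t\in\R,\ \gamma'\in\mathcal O).
\]
So the set of paths with bounded winding is open and closed, and the bound is locally uniform on it. As $\Omega$ is connected, (1) follows.

For (2) we use the identity
\[
\Theta_{\zeta\xi}(t,\gamma)=\Theta_\zeta(t,\wt\xi_t\gamma)+\Theta_\xi(t,\gamma).
\]
It holds because both sides are continuous in $t$, agree modulo $\Z$ and vanish at $t=0$. The paths $\wt\xi_t\gamma$ lie in the compact set $\mathcal K_\xi\gamma$, so (1) bounds the right hand side.
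\end{proof}

\begin{defn}[Equivariant map]
A bi-Lipschitz homeomorphism $F$ of $\R^n$ is \emph{equivariant} if there is a linear map $B:V\to\R^n$ such that
\[
F(z+v)=F(z)+Bv\qquad\text{for all }z\in Z,\ v\in V.
\]
The \emph{drift} of $F$ is the family
\[
\xi^F_t(z)=F^{-1}\bigl(F(z+te)-tBe\bigr).
\]
\end{defn}

We stress that equivariance is required only on $Z$. The drift records its failure elsewhere.

\begin{prop}\label{prop:wild}
Let $F$ be a bi-Lipschitz homeomorphism of $\R^n$ which equals $f_{\mathrm{per}}$ on $N$. Then $F$ is equivariant, and its drift is not tame.
\end{prop}

\begin{proof}
The map $F$ fixes $Z$, so it is equivariant with $B$ the inclusion of $V$. Choose $\gamma\in\Omega$ lying above $\{0\}\times(\overline T\setminus\Int Q_*)$. The set $V\times(\overline T\setminus\Int Q_*)$ is preserved by $g$, and $F=g$ on it. Hence
\[
\wt\xi^F_t\gamma=\wt g^{\,-1}\bigl(\wt g(\gamma+te)-te\bigr).
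\]
This is a $1$-periodic curve in $\Omega$.

The projection of $X$ which forgets the $V$-coordinate is a homotopy equivalence. Under it, the sphere swept out by $\wt g(\gamma+te)-te$, $0\leq t\leq1$, has the same image as $\wt g\Sigma$, where $\Sigma=[0,1]e+\gamma$. The image of $\Sigma$ itself is degenerate. By Proposition \ref{prop:model}(2), the sphere therefore generates $H_2(X)$. So does its image under the homeomorphism $\wt g^{\,-1}$ of $X$. Thus $|\Theta_{\xi^F}(j,\gamma)|=j$ for every positive integer $j$, and Lemma \ref{lem:tame}(1) shows that $\xi^F$ is not tame.
\end{proof}

\section{Polygons in the deformed solid tori}

Let $F$ be equivariant. The map $B$ is injective, so $V_F=B(V)$ has a $3$-dimensional orthogonal complement $E_F$. We write $\pi_F$ for the orthogonal projection onto $E_F$.

The set $F(\partial N)$ is invariant under the connected group $V_F$ of translations. Hence so is each component of its complement. We can therefore write
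\[
F(\Int N)=V_F+T_F,\qquad F(N)=V_F+\overline T_F,\qquad F(P)=V_F+y_F,
\]
where $T_F\subset E_F$ is open and $y_F\in T_F$. The set $T_F$ is bounded, because $F(N)$ lies within bounded distance of $F(P)$. Both $T_F$ and $\overline T_F$ are homotopy equivalent to a circle, and the inclusion of one in the other is a homotopy equivalence.

We have no further control on the shape of $T_F$. The next lemma does not need any.

\begin{lem}\label{lem:polygon}
No closed polygon in $T_F$ with at most $\nu$ edges generates $\pi_1(T_F)$.
\end{lem}

\begin{proof}
Suppose that $\Pi$ is such a polygon. After a small displacement of its vertices, $\Pi$ is a knot in $E_F$. A generic projection of it has at most $\nu^2/2$ crossings. By (K1), its Alexander rank is at most $\nu^2/2$.

The compact set $\overline T_F$ is a retract of the topological manifold with boundary $F(N)$, so it is an ANR. The inclusion $\Pi\subset\overline T_F$ is a homotopy equivalence. By Alexander duality,
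\begin{equation}\label{eq:duality}
H_1(E_F\setminus\overline T_F)\longrightarrow H_1(E_F\setminus\Pi)\cong\Z
\end{equation}
is an isomorphism.

Put $Y=\R^3\setminus T$ and
\[
U=\R^n\setminus F^{-1}(V_F+\Pi)\ \cong\ V_F\times(E_F\setminus\Pi).
\]
The hypersurface $\partial N$ is bicollared in $U$ and divides it into $V\times Y$ and $U\cap N$. By \eqref{eq:duality}, the map $H_1(V\times Y)\to H_1(U)$ is an isomorphism. So the part of the infinite cyclic cover $\wt U$ above $V\times Y$ is $V\times\wt Y$.

By the Mayer--Vietoris sequence, the kernel of $H_1(\wt Y;\Q)\to H_1(\wt U;\Q)$ lies in the image of $H_1(\partial\wt Y;\Q)$. This image is zero by (K3). Hence the Alexander rank of $\Pi$ is at least that of the core of $T$, which is $2\nu^2$ by (K2). This is a contradiction.
\end{proof}

\section{The estimate for a single factor}

The following proposition is the main step. The bi-Lipschitz constants of $F$ and $F'$ are arbitrary in it; only that of their ratio is restricted.

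\begin{prop}\label{prop:step}
Let $F$ and $F'$ be equivariant. Suppose that $h=F'F^{-1}$ is $L$-bi-Lipschitz or linear. If the drift of $F$ is tame, then so is the drift of $F'$.
\end{prop}

\begin{proof}
Let $B,B'$ be the linear maps associated with $F,F'$. Put
\[
h_t(z)=h(z+tBe)-tB'e,\qquad \zeta_t=F'^{-1}h_tF.
\]
By equivariance, $h_t=h$ on $F(Z)$. Hence $\zeta$ is a family, and substitution gives
\[
\xi_t^{F'}=\zeta_t\,\xi_t^F.
\]
By Lemma \ref{lem:tame}(2), it suffices to show that $\zeta$ is tame. If $h$ is linear, then $B'=hB$ and $\zeta_t=\id$. So we assume that $h$ is $L$-bi-Lipschitz.

Let $\mathcal H$ be the compact set of all $L$-bi-Lipschitz homeomorphisms of $\R^n$ which agree with $h$ on $F(Z)$. It contains every $h_t$. Each element of $\mathcal K_\zeta$ therefore covers a map $F'^{-1}\eta F$ with $\eta\in\mathcal H$.

\emph{Step 1: a test path.}
Put $p=F(0,y_*)$. Let $q$ be a point of $F(\partial N)$ nearest to $p$, and put
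\[
r=|p-q|,\qquad \sigma(s)=p+s(q-p)\quad(0\leq s\leq1).
\]
The segment $\sigma$ lies in $F(N)$ and meets the affine subspace $F(P)$ only at $p$. Moreover,
\begin{equation}\label{eq:clearance}
\dist\bigl(\sigma(s),F(\partial N)\bigr)=(1-s)r.
\end{equation}
Let $\alpha$ be the lift of $F^{-1}\sigma$ which starts at $a$. It is a path in $X$ ending at a point $b'\in\partial\wt N$. Join $b'$ to $b$ by a path $\alpha'$ in $\partial\wt N$, and let $\gamma=\alpha*\alpha'\in\Omega$ be the concatenation.

\emph{Step 2: a barrier.}
Put $q'=\pi_{F'}(h(q))\in\partial T_{F'}$. As $h$ is $L$-bi-Lipschitz,
\begin{equation}\label{eq:far}
|y_{F'}-q'|\geq\dist\bigl(h(p),F'(\partial N)\bigr)\geq r/L.
\end{equation}
Let $\Lambda\subset\overline T_{F'}$ be the straight segment which starts at $y_{F'}$, points directly away from $q'$, and stops when it first meets $\partial T_{F'}$. By \eqref{eq:far}, all points of $\Lambda$ are at distance at least $r/L$ from $q'$.

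The closed subset $F'^{-1}(V_{F'}+\Lambda)$ of $N$ is contractible and contains $P$. Let $\Lambda_1\subset\wt N$ be its lift containing $P_1$. We claim that
\begin{equation}\label{eq:zero}
H_2(\wt N\setminus\Lambda_1)\longrightarrow H_2(X)\quad\text{is zero.}
\end{equation}
A cycle in $\wt N\setminus\Lambda_1$ can be pushed slightly into $\Int\wt N$. We then apply the lift of $\pi_{F'}F'$, which maps $\Int\wt N$ onto the universal cover $\wt T_{F'}$. This cover is a contractible open $3$-manifold. The plane $P_1$ goes to a point $\wt y$, and $X\cap\Int\wt N\to\wt T_{F'}\setminus\{\wt y\}$ is a homotopy equivalence. The image cycle misses the lift of $\Lambda\cap T_{F'}$ at $\wt y$, which is an arc leaving every compact set.

The class of the cycle is the local degree at $\wt y$ of a $3$-chain which it bounds. This degree does not change as the point moves along the arc, and it is zero once the point has left the support of the chain. This proves \eqref{eq:zero}.

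\emph{Step 3: every path in $\mathcal K_\zeta\alpha$ misses the barrier.}
Such a path is the lift at $a$ of $F'^{-1}\eta\sigma$ for some $\eta\in\mathcal H$. Consider
\[
c=\pi_{F'}\circ\eta\circ\sigma.
\]
It is an $Lr$-Lipschitz path in $\overline T_{F'}$ from $y_{F'}$ to $q'$. Suppose that the lifted path meets $\Lambda_1$ at time $s_0$. Then $c(s_0)\in\Lambda$, so that
\[
r/L\leq|c(s_0)-q'|\leq Lr(1-s_0).
\]
In particular $1-s_0>1/(2L^2)$. By \eqref{eq:clearance}, and since $F'(\partial N)$ is $V_{F'}$-invariant,
\begin{equation}\label{eq:room}
\dist(c(s),\partial T_{F'})\geq\frac{(1-s)r}{L}>\frac{r}{2L^3}\qquad(0\leq s\leq s_0).
\end{equation}

Close up $c|_{[0,s_0]}$ by the part of $\Lambda$ from $c(s_0)$ back to $y_{F'}$. This loop lies in $T_{F'}$. Its lift leads from the point corresponding to $P_0$ to the point corresponding to $P_1$, so it generates $\pi_1(T_{F'})$.

Now cut $c|_{[0,s_0]}$ into $\nu-1>2L^4$ arcs, each of length less than $r/(2L^3)$. By \eqref{eq:room}, each arc lies in a round ball contained in $T_{F'}$, and so can be replaced by its chord. We obtain a closed polygon with at most $\nu$ edges which generates $\pi_1(T_{F'})$. This contradicts Lemma \ref{lem:polygon}.

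\emph{Step 4: conclusion.}
Let $\Omega'$ be the space of paths from $a$ to $b'$ in $\wt N\setminus\Lambda_1$. It is locally path connected, because $\wt N\setminus\Lambda_1$ is a manifold with boundary. By \eqref{eq:zero}, the map
\[
\Omega'\to\R/\Z,\qquad \omega\longmapsto\theta(\omega*\alpha'),
\]
has degree zero on every loop. So it lifts to a continuous function $\vartheta:\Omega'\to\R$.

By Step 3, $\mathcal K_\zeta\alpha$ is a compact subset of $\Omega'$, and $\vartheta$ is bounded on it. The maps $\wt\zeta_t$ fix $\alpha'$. Therefore
\[
\Theta_\zeta(t,\gamma)=\vartheta(\wt\zeta_t\alpha)-\vartheta(\alpha)
\]
is bounded, and $\zeta$ is tame.
\end{proof}

\part{Proof of the main theorems}

\section{The blow-up: passing to equivariant maps}

The next lemma loosely resembles the `hat' operation of \cite{Ry,Oh}. There equivariance is produced by modifying a map. Here it appears in a limit of rescalings, and it does so for all partial products of a factorization at once.

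\begin{lem}\label{lem:hat}
Let $F:\R^n\to\R^D$ be locally Lipschitz. There are a point $z_*\in(0,1)^k\times C$, a linear map $B:V\to\R^D$, and shifted scalings $\rho_j=\rho_{w_j,v_j}$ with $m_j=|w_j|\to\infty$ and $\rho_j(0)\to z_*$, such that
\[
F^j=A^{m_j}\bigl(F\circ\rho_j-F(\rho_j(0))\bigr)
\]
converges locally uniformly to a map $\wh F$ satisfying
\[
\wh F(z+v)=\wh F(z)+Bv\qquad\text{for all }z\in V\times C,\ v\in V.
\]
\end{lem}

\begin{proof}
Equip the space $\mathcal Q^{\mathbb N}$ of infinite words with the uniform Bernoulli measure. Let $y(\omega)\in C$ be the point coded by $\omega$, and let $\mu$ be the distribution of $y(\omega)$. The support of $\mu$ is $C$. Conditioned on $\omega$ beginning with $w$, the point $y(\omega)$ has distribution $(S_w)_*\mu$.

By Rademacher's theorem on each plane $V\times\{y\}$, the partial differential
\[
\Psi(x,\omega)=D_xF(x,y(\omega))
\]
is defined almost everywhere on $[0,1)^k\times\mathcal Q^{\mathbb N}$. It is bounded and measurable.

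Fix $j\geq1$. For $m\geq j$, partition this space into the cells $I\times[w]$, where $I$ is an $A$-adic cube of side $A^{j-m}$ and $[w]$ is the set of infinite words beginning with a word $w$ of length $m$. These partitions refine each other and generate the Borel sets. Apply the martingale convergence theorem to $|\Psi-B'|$ for all rational matrices $B'$. It follows that for almost every $(x_*,\omega_*)$, the mean of $|\Psi-\Psi(x_*,\omega_*)|$ over the cell containing $(x_*,\omega_*)$ tends to zero as $m\to\infty$.

Choose a point for which this holds for every $j$, with $x_*\in(0,1)^k$. Put $B=\Psi(x_*,\omega_*)$ and $z_*=(x_*,y(\omega_*))$. Choose $m_j\geq2j$ so that the mean over the corresponding cell $I_j\times[w_j]$ is at most $A^{-jk}/j$. Let $v_j$ be a point of $A^{-m_j}\Z^k$ nearest to the center of $I_j$. Then $\rho_j(0)\to z_*$. The cubes $I_j'=A^{m_j}(I_j-v_j)$ have side $A^j$ and bounded centers, and
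\begin{equation}\label{eq:mean}
\int_C\int_{I_j'}|D_xF^j(x,y)-B|\,dx\,d\mu(y)\leq\frac1j.
\end{equation}

The maps $F^j$ vanish at $0$. On each compact set they are eventually Lipschitz with a fixed constant. So a subsequence converges locally uniformly to a Lipschitz map $\wh F$. Let $\chi$ be a test function on $V$, and let $v\in V$. Integrating by parts and using \eqref{eq:mean}, we obtain in the limit
\[
\int_C\Bigl|\int_V\bigl(\wh F(x,y)\,\partial_v\chi(x)+\chi(x)\,Bv\bigr)\,dx\Bigr|\,d\mu(y)=0.
\]
The inner integral is continuous in $y$, so it vanishes for every $y\in C$. Thus $\wh F(\cdot,y)$ is affine with linear part $B$ for every $y\in C$.
\end{proof}

\section{Wrap-up of the proofs}

\subsection{Proofs of Theorem \ref{thm:main} and Theorem \ref{thm:manifold}}

Let $f$ be the map of Section \ref{sec:scaling}, and let $\varphi:\R^n\to M$ be a smooth embedding into the given open set. For Theorem \ref{thm:main} we take $M=\R^n$ and $\varphi=\id$. The extension of $\varphi f\varphi^{-1}$ by the identity is a compactly supported bi-Lipschitz homeomorphism of $M$. Suppose that it equals
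\[
h_d\circ\cdots\circ h_1,
\]
where each $h_i$ is an $L$-bi-Lipschitz homeomorphism or a $C^1$ diffeomorphism. Put $F_0=\varphi$ and $F_i=h_i\circ F_{i-1}$, so that $F_d=\varphi f$.

Regard $M$ as a Riemannian submanifold of a Euclidean space, by Nash's theorem, and apply Lemma \ref{lem:hat} to the single map $(f,F_0,\dots,F_d)$. We obtain a point $z_*$ and limits $\wh f,\wh F_0,\dots,\wh F_d$. By \eqref{eq:local} and Proposition \ref{prop:fper}, the map $f$ fixes $z_*$ and the points $\rho_j(0)$, and
\begin{equation}\label{eq:hatf}
\wh f=f_{\mathrm{per}}\qquad\text{on }V\times[0,1]^3\supset N.
\end{equation}

The maps $\rho_j$ converge to the constant $z_*$ uniformly on compact sets. Hence $\wh F_i$ takes its values in the tangent space $E_i$ of $M$ at $F_i(z_*)$, and
\begin{equation}\label{eq:metric}
|\wh F_i(z)-\wh F_i(z')|=\lim_jA^{m_j}\,d\bigl(F_i(\rho_jz),F_i(\rho_jz')\bigr).
\end{equation}
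Since $F_i$ is bi-Lipschitz near $z_*$, the map $\wh F_i:\R^n\to E_i$ is a bi-Lipschitz embedding. Its image is closed, and it is open by invariance of domain. So $\wh F_i$ is a homeomorphism onto $E_i$.

If $h_i$ is $L$-bi-Lipschitz, then so is $\wh F_i\wh F_{i-1}^{-1}$, by \eqref{eq:metric}. If $h_i$ is of class $C^1$, then $\wh F_i\wh F_{i-1}^{-1}$ is its differential at $F_{i-1}(z_*)$. In the same way,
\[
\wh F_0=d\varphi(z_*),\qquad \wh F_d=d\varphi(z_*)\circ\wh f.
\]

Identify each $E_i$ with $\R^n$ by a linear isometry. By Lemma \ref{lem:hat} and Lemma \ref{lem:C}(2), all members of the sequence
\[
\id,\ \wh F_0,\ \wh F_1,\ \dots,\ \wh F_d,\ \wh f
\]
are equivariant. Each is obtained from its predecessor by composing with a map that is $L$-bi-Lipschitz or linear. The drift of the identity is tame, so repeated use of Proposition \ref{prop:step} shows that the drift of $\wh f$ is tame. By \eqref{eq:hatf} and Proposition \ref{prop:wild}, it is not. This contradiction proves both theorems. \qed

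\subsection{Proof of Corollary \ref{cor:smooth}}

The diffeomorphisms $f^{(m)}$ of Section \ref{sec:scaling} are smooth, volume preserving and $K$-bi-Lipschitz. By Proposition \ref{prop:model}(1), each is the endpoint of a compactly supported smooth isotopy of $\R^4$, multiplied by the identity of $\R^{n-4}$. Subdividing the isotopy shows that $f^{(m)}\in\Lip_L(\R^n)$.

Suppose that infinitely many $f^{(m)}$ are compositions of $d$ maps which are $L$-bi-Lipschitz, with $d$ fixed. Since $f^{(m)}(0)=0$, we may insert translations so that all factors fix the origin. By the Arzel\`a--Ascoli theorem, the factors converge along a subsequence. Hence $f^{(\infty)}\in\Lip_L(\R^n)$.

For $M=\R^n$ and $\varphi=\id$, however, the preceding proof uses only that $f$ is bi-Lipschitz and equals $f_{\mathrm{per}}$ on $[0,1]^k\times\R^3$. By \eqref{eq:local} it applies equally to $f^{(\infty)}$, and gives a contradiction. \qed

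\begin{thebibliography}{AIPS}

\bibitem[AM]{AM} Alberti, G. and Marchese, A., \emph{On the differentiability of Lipschitz functions with respect to measures in the Euclidean space}, Geom. Funct. Anal. \textbf{26} (2016), 1--66.

\bibitem[AIPS]{AIPS} Astala, K., Iwaniec, T., Prause, I. and Saksman, E., \emph{Bilipschitz and quasiconformal rotation, stretching and multifractal spectra}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{121} (2015), 113--154.

\bibitem[BG]{BG} Budney, R. and Gabai, D., \emph{Knotted $3$-balls in $S^4$}, preprint, arXiv:1912.09029.

\bibitem[BK]{BK} Burago, D. and Kleiner, B., \emph{Separated nets in Euclidean space and Jacobians of biLipschitz maps}, Geom. Funct. Anal. \textbf{8} (1998), 273--282.

\bibitem[DRS]{DRS} David, G. C., Romney, M. and Schul, R., \emph{Factorization and piecewise affine approximation of bi-Lipschitz mappings on large sets}, preprint, 2024.

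\bibitem[Da]{Da} Dax, J.-P., \emph{\'Etude homotopique des espaces de plongements}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{5} (1972), 303--377.

\bibitem[FM]{FM} Fletcher, A. and Markovic, V., \emph{Decomposing diffeomorphisms of the sphere}, Bull. Lond. Math. Soc. \textbf{44} (2012), 599--609.

\bibitem[FH]{FH} Freedman, M. H. and He, Z.-X., \emph{Factoring the logarithmic spiral}, Invent. Math. \textbf{92} (1988), 129--138.

\bibitem[Ga]{Ga} Gabai, D., \emph{Self-referential discs and the light bulb lemma}, Comment. Math. Helv. \textbf{96} (2021), 483--513.

\bibitem[Ge]{Ge} Gehring, F. W., \emph{Topics in quasiconformal mappings}, Proceedings of the International Congress of Mathematicians (Berkeley, 1986), Amer. Math. Soc., 1987, 62--80.

\bibitem[Li]{Li} Lickorish, W. B. R., \emph{An Introduction to Knot Theory}, Graduate Texts in Mathematics 175, Springer, 1997.

\bibitem[Ma1]{Ma1} Mather, J. N., \emph{The vanishing of the homology of certain groups of homeomorphisms}, Topology \textbf{10} (1971), 297--298.

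\bibitem[Ma2]{Ma2} \bysame, \emph{Commutators of diffeomorphisms}, Comment. Math. Helv. \textbf{49} (1974), 512--528.

\bibitem[Mc]{Mc} McMullen, C. T., \emph{Lipschitz maps and nets in Euclidean space}, Geom. Funct. Anal. \textbf{8} (1998), 304--314.

\bibitem[Mo]{Mo} Moser, J., \emph{On the volume elements on a manifold}, Trans. Amer. Math. Soc. \textbf{120} (1965), 286--294.

\bibitem[Oh]{Oh} Oh, Y.-G., \emph{Simplicity of the contactomorphism group of finite regularity}, preprint, arXiv:2403.18261.

\bibitem[Ry]{Ry} Rybicki, T., \emph{Commutators of contactomorphisms}, Adv. Math. \textbf{225} (2010), 3291--3326.

\bibitem[Se]{Se} Serre, J.-P., \emph{Trees}, Springer, 1980.

\end{thebibliography}
\end{document}
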